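\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,array}
\swapnumbers
\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{example}[subsection]{Example}
\renewcommand\labelenumi{\rm(\roman{enumi})}
\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\Cl}{\operatorname{Cl}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\QH}{\operatorname{QH}}
\newcommand{\tC}{\mathrm C}\newcommand{\tD}{\mathrm D}\newcommand{\tP}{\mathrm P}
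\newcommand{\pt}{\mathrm{pt}}\newcommand{\ca}{\mathrm{cA}_1}
\newcommand{\bil}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Rationality of singular Fano threefolds]{Rationality of Fano threefolds with terminal Gorenstein singularities: arbitrary genus and class group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Prokhorov's classification of nonrational Fano threefolds with terminal Gorenstein singularities to all values of the genus and of the rank of the class group. If a small $\QQ$-factorialization has only $\ca$ points, then the resulting conditions are also sufficient. In particular, we determine which nodal Fano threefolds, factorial or not, are rational.
\end{abstract}
\maketitle

\section{Introduction}

The rationality of a singular Fano threefold depends on its Weil divisors, not only on its deformation family. For example, a factorial nodal quartic is never rational \cite{Mel}, while a general determinantal quartic is nodal and rational. We work over $\CC$, and a \emph{Fano threefold} always has at worst terminal Gorenstein singularities. Its genus is $g=\frac12(-K_X)^3+1$. Our starting point is a result of Prokhorov.

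\begin{theorem}[{\cite{P1}, \cite[Theorem 1.1]{P2}}]\label{th:1}
A nonrational Fano threefold with class group of rank $1$ is one of the following: a threefold $Y_{2g-2}$ of index $1$ and genus $g\le6$; a smooth threefold $Y_{14}$ of genus $8$; a del Pezzo threefold $B_d$ of degree $d\le2$; a smooth cubic $B_3$.
\end{theorem}

If $\rho(X)=1$ and $\rk\Cl(X)=2$, then the two small $\QQ$-factorializations of $X$ form a Sarkisov link
\[
Y\xleftarrow{\ f\ }\hat X\dashrightarrow\hat X'\xrightarrow{\ f'\ }Y'.
\]
For $g\ge5$, Prokhorov \cite[Theorem 1.2]{P2} showed that a nonrational $X$ has one of twelve links. He proved nonrationality for all members of six of these families and for general members of the other six. We remove the restriction on $g$ and replace generality by an explicit condition. Call $X$ \emph{almost nodal} if its small $\QQ$-factorializations have at worst $\ca$ points. This holds if $X$ is nodal, and also if $X$ has a projective small resolution.

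We denote the types of extremal contractions as follows.
\begin{itemize}
\item $\tD_d$ is a del Pezzo fibration of degree $d$ over $\PP^1$.
\item $\tC_\delta$ is a conic bundle over $\PP^2$ with discriminant of degree $\delta$. For $\delta=5$ we require it to be standard, with odd theta-characteristic.
\item $(Y;m,p)$ is the blowup of a curve of degree $m$ and arithmetic genus $p$ on a threefold $Y$ from Theorem~\ref{th:1}.
\item $(Y;\pt)$ and $(Y;\ca)$ are the blowups of a smooth point and of a $\ca$ point on such a threefold.
\item $\tP$ is the contraction of $\PP^2$ to a point $\frac12(1,1,1)$.
\end{itemize}

\begin{theorem}\label{th:2}
Let $X$ be a nonrational Fano threefold with $\rho(X)=1$, $\rk\Cl(X)=2$ and $g\le4$. Then its link is one of the $36$ links in the table. In a symmetric link, $f$ and $f'$ have the same type.
\begin{center}\renewcommand{\arraystretch}{1.25}
\begin{tabular}{c|>{\raggedright\arraybackslash}p{7cm}|>{\raggedright\arraybackslash}p{4.2cm}}
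$g$&\rm symmetric links&\rm non-symmetric links\\\hline
$4$&$\tD_3$, $\tC_6$, $(Y_{10};1,0)$&
$\tD_2$ -- $(B_1;\ca)$\newline $\tD_4$ -- $(Y_8;\ca)$\newline
$\tC_5$ -- $(Y_{14};3,0)$\newline $\tC_7$ -- $\tP$\newline
$(Y_{14};\pt)$ -- $(B_3;4,0)$\\\hline
$3$&$\tD_2$, $\tD_4$, $\tC_6$, $(Y_6;\ca)$, $(Y_{10};2,0)$, $(Y_{14};4,0)$&
$\tD_3$ -- $\tP$\newline $\tC_7$ -- $(Y_8;1,0)$\newline
$(Y_{14};5,1)$ -- $(B_3;5,1)$\\\hline
$2$&$\tD_1$, $\tD_3$, $\tD_4$, $\tC_5$, $\tC_6$, $\tC_7$, $\tC_8$, $\tP$,
$(Y_4;\ca)$, $(Y_{10};\pt)$, $(Y_6;1,0)$, $(Y_8;2,0)$, $(Y_{10};3,0)$,
$(Y_{10};4,1)$, $(Y_{14};5,0)$, $(Y_{14};6,1)$, $(B_2;3,0)$, $(B_3;5,0)$, $(B_3;6,2)$&\\\hline
\end{tabular}
\end{center}
Conversely, every almost nodal $X$ with a link from this table, or from the table of \cite[Theorem 1.2]{P2}, is nonrational.
\end{theorem}

For smooth $\hat X$, most of these links appear in \cite{CM,JPR,Tak}. Numerical lists for terminal quartics were given by Kaloghiros \cite{Kal}. We do not discuss the existence of the individual links.

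We now drop all restrictions on $g$, $\rho(X)$ and $\Cl(X)$. Put $H=-K_X$ and $\bil D{D'}=H\cdot D\cdot D'$, computed on a small $\QQ$-factorialization. A prime divisor $D$ is \emph{fixed} if $\dim|D|=0$. It is a \emph{plane} if $\bil HD=1$ and $\bil DD=-2$. In that case $|H|$ maps it isomorphically onto a linear plane, by Lemma~\ref{lem:bs}. Two planes $\Pi_1,\Pi_2$ are \emph{adjacent} if their images are distinct and $\bil{\Pi_1}{\Pi_2}=1$.

\begin{definition}
A Fano threefold $X$ is \emph{primitive} if
\begin{itemize}
\item[(P1)] every fixed prime divisor is a plane;
\item[(P2)] $\bil G{\Pi_1}\equiv\bil G{\Pi_2}\bmod3$ for all adjacent planes $\Pi_1,\Pi_2$ and all $G\in\Cl(X)$.
\end{itemize}
A \emph{Mori model} of $X$ is a Mori fiber space obtained from a small $\QQ$-factorialization by a possibly empty sequence of Mori contractions of divisors to curves.
\end{definition}

\begin{theorem}\label{th:3}
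Every Fano threefold is transformed into a primitive one by finitely many of the birational contractions of Lemma~\ref{lem:red}. These preserve the property of being almost nodal. If $X$ is primitive and nonrational, then one of the following holds:
\begin{enumerate}
\item $X$ is one of the threefolds of Theorem~\ref{th:1};
\item $X$ has a Mori model $Y\to\PP^1$ of degree $d\le4$ with $(-K_Y)^3\le2d$;
\item $X$ has a Mori model which is a conic bundle $Y\to Z$ with discriminant $\Delta$ such that $2K_Z+\Delta$ is nef;
\item $X$ has a Mori model of type $\tC_5$;
\item $X$ is a quartic $yc=\ell_1\ell_2\ell_3\ell_4$ in $\PP^4$, or a sextic $yc=\ell_1\cdots\ell_kh$ in $\PP(1^4,3)$ with $1\le k\le6$. Here $y$ is the last coordinate, $\deg c=3$, and the $\ell_i$ are pairwise non-proportional linear forms in the other coordinates. Moreover, $H$ and the planes $y=\ell_i=0$ span $\Cl(X)_\QQ$.
\end{enumerate}
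Conversely, an almost nodal Fano threefold satisfying one of these conditions is nonrational.
\end{theorem}

Thus we obtain a rationality criterion for all almost nodal Fano threefolds. It covers nodal quartics, sextic double solids, and intersections of a quadric and a cubic, with arbitrary defect. Earlier results treat factorial nodal quartics \cite{Mel} and sextic double solids \cite{CP}, and nodal quartic double solids \cite{CPS,CKPZ}. The reduction for threefolds without planes is due to Prokhorov \cite[\S3]{P1}; see also \cite{Kal} and \cite[Theorem 1.4]{P2}. We do not decide the rationality of all threefolds in the lists that are not almost nodal. Some of them are rational, see Example~\ref{ex}.

Our obstruction to rationality comes from quantum cohomology \cite{KKPY,Ir}, in the form given by Cai \cite{Cai}. We use the recent preprints \cite{CKPZ} for smooth conic bundles and \cite{CCKKM} for smooth $Y_{10}$. In Sect.~3 we show that the obstruction passes from a smoothing to a factorial threefold with $\ca$ points. We compute it in Sect.~4. Theorems~\ref{th:2} and~\ref{th:3} are proved in Sect.~5 and~6.

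\section{Preliminaries}

\subsection{Notation}\label{not}
Let $X$ be a Fano threefold. By $\hat X$ we denote any of its small $\QQ$-factorializations, and we identify divisors on all of them. They are factorial and connected by flops, so they have the same analytic singularities \cite{Kol}. The form $\bil\cdot\cdot$ has signature $(1,\rk\Cl(X)-1)$, by \cite{RS} and the Hodge index theorem. The \emph{degree} of a divisor $D$ is $\bil HD$.

Let $S\in|H|$ be general. If $|H|$ is base point free, then $S$ is a smooth K3 surface and $\bil\cdot\cdot$ is the intersection form of the restrictions to $S$. In this case $|H|$ defines an embedding or a double cover of a variety of minimal degree \cite{IP}.

The threefold $\hat X$ is a Mori dream space. Its Mori contractions are listed in \cite{Cut}, and none of them is small. If a divisor is contracted to a curve, then the image is smooth along this curve. A prime divisor either is nef on some $\hat X$ or is contracted on some $\hat X$.

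A nonzero nef divisor $D$ has $h^0(D)\ge2$. If $D$ is big, this follows from $h^0(D)=h^0(D-H)+\frac12\bil DD+2$. Otherwise $D$ is the pullback of an ample Cartier divisor on $\PP^1$ or on a surface with big anticanonical class, and we apply Riemann--Roch there. Hence the fixed prime divisors are exactly the contractible ones.

A \emph{fibration} on $X$ is a contraction of some $\hat X$ onto a curve or a surface. If $\rk\Cl(X)\ge2$, the effective cone is spanned by fixed divisors and by pullbacks from bases of fibrations.

\subsection{Rational fibrations}\label{rat}
We use the following facts about nonrational threefolds; see \cite[\S4]{P2} and \cite{P18}.

A del Pezzo fibration over $\PP^1$ has degree $d\le4$. Hence, for $d\ge3$, the generic fiber either has Picard group $\ZZ K$ or has a conic bundle. For $d=3$, in the latter case it contains a line.

The discriminant of a conic bundle over a rational surface has degree at least $4$ on every ruling. A Mori conic bundle over $\PP^2$ is of type $\tC_\delta$ with $\delta\ge5$. Conversely, conic bundles of type $\tC_5$ are nonrational.

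\begin{lemma}\label{lem:bs}
If $|H|$ has base points, then $X$ contains no plane. If in addition $\rho(X)=1$, then $g=2$ and $H\sim F+F'$, where $F,F'$ are fibers of del Pezzo fibrations of degree $1$.
\end{lemma}

\begin{proof}
Let $g=2$. By \cite{JR}, $X$ is a complete intersection of type $(2,6)$ in $\PP(1^4,2,3)$ whose quadric involves only the variables of weight $1$. The quadric has rank $4$ since the singularities are isolated. Its rulings give $F$ and $F'$. A surface of degree $1$ is vertical for one of them, so it is a whole fiber and not a plane.

Let $g\ge3$. By \cite[proof of Theorem 4.1]{P1}, $S$ is smooth and $H|_S\sim\sigma+gF|_S$. Here $\sigma$ is a $(-2)$-curve, and $|F|$ is a pencil of surfaces of degree $1$, coming from the ruling of the anticanonical image. If $\rho(X)=1$, the same proof gives $g=3$ and a surface cutting out $\sigma$ on $S$, that is, a plane.

It remains to exclude a plane $\Pi$. The only possible $(-2)$-curve of degree $1$ on $S$ is $\sigma$. So $g=3$ and $H-\Pi\sim3F$. On the model where $\Pi$ is contracted we have $\Pi^3\in\{3,4\}$. Then $(H-\Pi)^3=-5-\Pi^3$ is not divisible by $27$, a contradiction.
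\end{proof}

\section{Quantum cohomology of singular threefolds}

\subsection{Notation}
In this section $X$ is a rationally connected projective factorial threefold with at worst $\ca$ points $xy+z^2+w^n=0$. The blowup of such a point is again a threefold of this kind. Repeated blowups give a resolution $\pi\colon V\to X$ with $K_V=\pi^*K_X+\sum a_iE_i$ and $a_i\ge1$. Identify $N_1(X)$ with the annihilator of the $E_i$ in $N_1(V)$, and put
\[
\mathsf H(X)=H^0\oplus N^1(X)\oplus N_1(X)\oplus H^6\subset H^{\rm even}(V,\CC).
\]
The Poincar\'e pairing $(\cdot,\cdot)$ is nondegenerate on $\mathsf H(X)$.

Let $\Lambda$ be an algebraic closure of the fraction field of the Novikov ring of $V$. A divisor $D$ defines a derivation of $\Lambda$ by $\partial_DQ^\beta=(D\cdot\beta)Q^\beta$. Define a product on $\QH(X)=\mathsf H(X)\otimes\Lambda$ by
\[
(a\star b,c)=\sum_{\beta\in N_1(X)}\langle a,b,c\rangle^V_\beta\,Q^\beta,
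\]
where the brackets are Gromov--Witten invariants of genus $0$. For smooth $X$ this is the even small quantum cohomology. Associativity in general is proved in Proposition~\ref{prop:blow}. Divisors generate $\mathsf H(X)$ under the cup product, so they generate $\QH(X)$. Let $\lambda(X)$ be the largest length of a local factor of $\QH(X)$.

\begin{theorem}\label{th:obs}
Let $X$ be smooth. If $X$ is rational, then $\lambda(X)\le2$. If $X\to Z$ is a standard conic bundle with $2K_Z+\Delta$ nef, then $\lambda(X)\ge3$.
\end{theorem}

\begin{proof}
For the even big quantum cohomology at the geometric generic point, these assertions are \cite[Theorem 5.6]{Cai} (see \cite[\S2]{CKPZ}) and \cite[Theorem 3.1]{CKPZ}. A Frobenius algebra has a geometric local factor of length at least $3$ exactly when its nilradical has nonzero square. Let $\cA$ be the big algebra over $\Lambda[[t]]$, where $t=(t_j)$ are coordinates on $H^4\oplus H^6$. It suffices to show that $\cA\simeq\QH(X)[[t]]$ as rings.

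Choose a homogeneous basis $e_a$ of $H^2\oplus H^4\oplus H^6$, with corresponding derivations $\partial_a$. Write $\cA=\Lambda[[t]][p_a]/I$, where $p_a\mapsto e_a$. The operators $z\partial_a+e_a\star$ commute. The ideal $I$ consists of the reductions modulo $z$ of the polynomials in these operators that annihilate $1$. Taking commutators shows that $I$ is closed under the Poisson bracket; cf.\ \cite{HMT}.

Since divisors generate, for each $j$ the ideal $I$ contains an element $p_j-\varphi_j$, where $\varphi_j$ is a polynomial in the divisor variables. The bracket with it is a derivation $\delta_j$ of $\cA$ with $\delta_j(t_i)=\delta_{ij}$. Taylor expansion with respect to $\delta_1$ gives $\cA\simeq(\cA/t_1)[[t_1]]$. The other $\delta_j$ descend to $\cA/t_1$, and we continue.
\end{proof}

The next lemma is in the spirit of Li and Ruan \cite{LR}. Give weight $1$ to curve classes and weight $2$ to the point class.

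\begin{lemma}\label{lem:gw}
Let $\gamma_j\in\mathsf H(X)$ be curve or point classes of total weight $w$, and let $\epsilon_1,\dots,\epsilon_k$ be curve classes killed by $\pi_*$.
\begin{enumerate}
\item If $\pi_*\beta\ne0$ and $\langle\gamma_1,\dots,\epsilon_1,\dots,\epsilon_k\rangle^V_\beta\ne0$, then $w\le-K_X\cdot\pi_*\beta$. Equality implies $k=0$ and $\beta\in N_1(X)$.
\item If $X_t$ is a smoothing of $X$, then $\QH(X)$ and $\QH(X_t)$ have the same structure constants.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute the invariants with pseudoholomorphic spheres \cite{MS,Sie}. Put $\mathcal E=\bigcup E_i$. Represent multiples of the $\gamma_j$ by general disjoint cycles off $\mathcal E$, and the $\epsilon_i$ by cycles in $\mathcal E$. Take a small neighborhood of $\mathcal E$ containing no other compact curves. Perturb the complex structure generically outside it, to a tame structure $J$.

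Every simple $J$-sphere $C\not\subset\mathcal E$ is then regular, and moves in a family of real dimension $-2K_V\cdot C$. So $-K_V\cdot C\ge0$, and the cycles $\gamma_j$ met by $C$ have total weight at most $-K_V\cdot C$.

(i) There is a stable $J$-curve of class $\beta$ meeting all the cycles. Let $C_b$ be the simple spheres underlying its components outside $\mathcal E$, and let $n_b$ be their multiplicities. Then
\begin{equation}\label{eq:w}
w\le\sum_bn_b(-K_V\cdot C_b)=-K_X\cdot\pi_*\beta-\sum_{b,i}n_ba_i\,E_i\cdot C_b.
\end{equation}
Here $E_i\cdot C_b\ge0$, with equality only if they are disjoint. If $w=-K_X\cdot\pi_*\beta$, then the whole curve misses $\mathcal E$, since it is connected.

(ii) The Milnor fibers are $2$-connected, so $H^2(X)=H^2(X_t)$. By duality, $\mathsf H(X)=\mathsf H(X_t)$. By the divisor and dimension axioms, it suffices to compare the invariants with insertions $\gamma_j$ and $w=-K_X\cdot\beta$.

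Embed the family in $\PP^N$ and move the cycles into $X_t$. Extend $J$ to a family of tame structures $J_t$ on $\PP^N$ which preserve $X_t$ and are standard near $\operatorname{Sing}X$. As $t\to0$, constrained $J_t$-curves in $X_t$ subconverge to connected curves in $X$. The components of a limit lift to $V$, so by \eqref{eq:w} the limit misses $\operatorname{Sing}X$.

Hence for small $t$ all these curves avoid a fixed neighborhood of $\operatorname{Sing}X$. Away from the singular points the family is differentiably trivial. So we can transport $J_t$ to a small perturbation of $J$ on $V$. The two constrained moduli spaces then coincide, together with their neighborhoods, and the invariants are equal.
\end{proof}

\subsection{Collisions of characters}\label{coll}
Assume that $\QH(X)$ is associative, and put $c_1=-K_X$. Every character $\chi$ and every divisor $D$ satisfy
\begin{equation}\label{eq:chi}
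\chi(D)=\partial_D\chi(c_1).
\end{equation}
Indeed, let $\mu$ be the grading by codimension. The divisor and dimension axioms give $\partial_D(c_1\star)=D\star-[\mu,D\star]$. Multiply by the projector $P$ onto the local factor of $\chi$ and take traces. The commutator contributes zero. So does $(\partial_DP)\,c_1\star$, because $\partial_DP$ is off-diagonal with respect to $P$.

Let $\KK$ be the field of Puiseux series in $s$ over $\Lambda$, with valuation $v$ and valuation ring $O$. Let $G$ be a divisor whose degree is bounded below on the classes occurring in $\star$. Extend scalars to $\KK$ by $Q^\beta\mapsto Q^\beta s^{G\cdot\beta}$. The $\partial_D$ act on coefficients. On elements algebraic over the structure constants we have $\partial_G=s\partial_s$.

Let $\cB$ be an $O$-order in a direct factor of this algebra. Assume that $\cB$ contains the divisors and that the pairing on it is perfect. A local factor $R$ of its special fiber lifts to a factor of $\cB$. Let $\chi\ne\chi'$ be characters of this factor. Put $\psi=\chi-\chi'$ and $e=v(\psi(c_1))$. By \eqref{eq:chi} we have $0<e<\infty$ and
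\begin{equation}\label{eq:psi}
v(\psi(D))\ge e\ \text{ for all }D,\qquad v\bigl(\psi(G)-e\psi(c_1)\bigr)>e.
\end{equation}
Divide $\psi|_\cB$ by the largest possible power of $s$ and reduce. We get a nonzero linear form $\xi$ on $R$ that kills $1$ and $\mathfrak m_R^2$. We call it a \emph{direction}.

\smallskip
\emph{If $\dim R\ge4$ and $\lambda(X)\le2$, then two directions, possibly equal, are orthogonal for the dual pairing.}
\smallskip

Indeed, list the characters with their multiplicities, which are at most $2$. Choose four entries with $\chi_1\ne\chi_2$ and $\chi_3\ne\chi_4$. The pairing identifies a character with a socle element of its local factor. So distinct characters are orthogonal, and a character of multiplicity $2$ is isotropic. Thus $(\chi_1-\chi_2,\chi_3-\chi_4)=0$.

\begin{proposition}\label{prop:blow}
Let $X'\to X$ be the blowup of a singular point. If $\QH(X')$ is associative, then so is $\QH(X)$. If moreover $\lambda(X)\ge3$, then $\lambda(X')\ge3$.
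\end{proposition}

\begin{proof}
Let $E$ be the exceptional quadric and $l$ the class of a line on it. Then $E^3=2$ and $E\cdot l=-1$. The space $\mathsf H(X')$ is the orthogonal sum of $\mathsf H(X)$ and the span of $E,l$.

\emph{Step 1: local invariants.} For $d=1,2,3$, the invariant $\langle l,\dots,l\rangle_{dl}$ with $d$ insertions equals $-2,-1,-2$.

First let $E\simeq\PP^1\times\PP^1$. Then $l$ restricts to minus a point. The curves through $d$ general points have bidegree $(1,d-1)$ or $(d-1,1)$. For each bidegree they form a $\PP^{d-1}$ with obstruction bundle $\OO(-1)^{d-1}$, and contribute $(-1)^d(-1)^{d-1}=-1$.

In general, deform the germ to $xy+z^2+w^2(w-t)^{n-2}$. After blowing up the origin, the remaining singularities form a trivial family. So the resolutions form a smooth family, in which the invariants of contracted classes are constant. For $t\ne0$ the quadric is smooth.

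\emph{Step 2: the leading term.} Apply the substitution of \ref{coll} to $X'$ with $G=E$. Put $\hat l=Q^{-l}l$, so that $v((E,\hat l))=1$. Let $\cL_0$ be the $\Lambda[[s]]$-span of $\mathsf H(X)$, and $\cL_1$ that of $E,\hat l$.

Consider a term of the three-point function with $\pi_*\beta\ne0$ and $k$ insertions of $\hat l$. By the dimension axiom its valuation is $E\cdot\beta+k=-K_X\cdot\pi_*\beta-w$. By Lemma~\ref{lem:gw}(i) this is positive, except for the terms defining $\QH(X)$. Together with Step 1, this shows that the three-point function is integral on $\cL_0\oplus\cL_1$. Modulo $s$, it is the direct sum of that of $X$ and the cubic form
\[
xE+y\hat l\longmapsto2x^3-6x^2y+6xy^2-2y^3=2(x-y)^3.
\]
Put $\eta_\pm=E\pm\hat l$ and $\cM=s\cL_0\oplus\cL_1$. The lattice $\cM$ is $s$ times the dual of $\cL_0\oplus\cL_1$. Hence, for $a,b\in\cL_0$, we have modulo $\cM$
\[
a\star b\equiv a\star_Xb,\qquad a\star\cL_1\equiv\eta_+\star\cL_1\equiv0,\qquad E\star E\equiv us^{-1}\eta_-,\quad u\in\Lambda^*.
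\]

\emph{Step 3: an order.} The operator $sE\star$ preserves $\cM$. Its reduction has rank $1$, and $\eta_-$ is an eigenvector with nonzero eigenvalue. By Hensel's lemma it has a simple eigenvalue with eigenvector $\varepsilon\equiv\eta_-\bmod s\cM$. So the algebra splits as $\KK\varepsilon\times\cA$.

In $\cA$ we have $2E\equiv\eta_+$ modulo the image of $s\cM$. Hence $\cL_0\oplus\Lambda[[s]]E$ is a subring of $\cA$, and $s\cL_0\oplus\Lambda[[s]]E$ is an ideal in it. This subring contains $c_1=-K_X-E$. So every character of $\cA$ has $v(\chi(c_1))\ge0$, and then $v(\chi(E))>0$ by \eqref{eq:chi}. Thus $E$ is nilpotent modulo $s$. Since $E\star E$ is proportional to $E$ modulo $s$, it is divisible by $s$.

Therefore $\cL_0$ and $\phi=s^{-1/2}E$ span an $O$-order $\cB$. Its special fiber is the orthogonal sum $\QH(X)\oplus\Lambda\phi$. Here $\QH(X)$ is a subalgebra, $\Lambda\phi$ is a module over it, $\phi^2\in\QH(X)$, and $(\phi,\phi)\ne0$. In particular, $\QH(X)$ is associative.

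\emph{Step 4.} Let $R_0$ be a local factor of $\QH(X)$ of length at least $3$. Its idempotent cuts out $R=R_0$ or $R=R_0\oplus\Lambda\phi$. In the second case $\phi^2$ lies in the socle of $R_0$, so $R$ is local as well.

By \eqref{eq:psi}, $v(\psi(\phi))=e-\frac12$, while $v(\psi(D))\ge e$ for all divisors. So every direction vanishes on the divisors of $X$, and hence on $R_0$. If $R=R_0$, there is no direction, and the lifted factor stays local over $\KK$. Otherwise $\dim R\ge4$ and all directions are multiples of $(\phi,\cdot)$. No two of them are orthogonal. In both cases $\lambda(X')\ge3$.
\end{proof}

Induction along $V\to X$, with Lemma~\ref{lem:gw}(ii) and Theorem~\ref{th:obs}, gives the following.

\begin{theorem}\label{th:sm}
If $X$ has a smoothing $X_t$ with $\lambda(X_t)\ge3$, then $X$ is not rational.
\end{theorem}

\section{Nonrationality criteria}

\subsection{Toric relations}\label{mirror}
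Let $T$ be a projective toric orbifold with toric divisors $D_i$. Let $V$ be a smooth rationally connected threefold which is a complete intersection of nef divisors $L_j$ and misses the orbifold points. Assume that $H^2(T,\QQ)\to H^2(V,\QQ)$ is onto. Put
\[
[D]_n=\frac{\prod_{j\le n}(D+jz)}{\prod_{j\le0}(D+jz)},\qquad
I=\sum_\beta Q^\beta\frac{\prod_j[L_j]_{L_j\cdot\beta}}{\prod_i[D_i]_{D_i\cdot\beta}}.
\]
The sum runs over integral classes in the Mori cone of $T$, and the coefficients are restricted to $V$. Suppose that only classes with $-K_V\cdot\beta\ge0$ contribute. The mirror theorem \cite{Giv}, \cite[Theorem 1.1]{Wang} says that $I$ is a scalar multiple of the $J$-function of $V$ at a parameter $\tau\in H^0\oplus H^2$ vanishing at $Q=0$.

So, after an injective change of Novikov variables, the elements $\tilde D=D+\partial_D\tau$ generate $\QH(V)$. Every operator $P(z\partial_D+D,Q,z)$ annihilating $I$ gives a relation $P(\tilde D,Q,0)=0$. We omit the tildes. In particular, each integral $\beta$ with all $L_j\cdot\beta\ge0$ gives the standard relation
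\begin{equation}\label{eq:bat}
\prod_{D_i\cdot\beta>0}D_i^{D_i\cdot\beta}=Q^\beta\prod_{D_i\cdot\beta<0}D_i^{-D_i\cdot\beta}\prod_jL_j^{L_j\cdot\beta}.
\end{equation}
If $T$ is a toric bundle over $\PP^1$ and only vertical classes are kept, it suffices that the $L_j$ be nef on the fibers.

The generators embed $\operatorname{Spec}\QH(V)$ in a vector space. Suppose that some homogeneous relations define a finite scheme $\Sigma$ in its projectivization. Suppose also that each point of $\Sigma$ admits a relation $P_{n+1}=P_n$ between forms of degrees $n+1$ and $n$, with $P_n\ne0$ at that point. This relation determines the radial coordinate, so the part of the spectrum outside the origin embeds in $\Sigma$. Therefore
\begin{equation}\label{eq:count}
\lambda(V)\ge2\rho(V)+2-\operatorname{length}\Sigma.
\end{equation}

As in \cite{CKPZ} for conic bundles, the next proof starts from the vertical curves.

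\begin{proposition}\label{prop:dp}
Let $V\to\PP^1$ be a del Pezzo fibration of degree $d\le4$, with $V$ smooth and $\rho(V)=2$. If $(-K_V)^3\le2d$, then $\lambda(V)\ge3$.
\end{proposition}

\begin{proof}
Let $F$ be a fiber. The relative anticanonical ring embeds $V$ in a split weighted projective bundle over $\PP^1$. Choose a $\QQ$-divisor $x$ such that the equations have class $6x$, $4x$, $3x$, or $2x\pm bF$, for $d=1,2,3,4$ respectively. Coordinates of weight $2$ and $3$ then have classes $2x$ and $3x$. Those of weight $1$ have classes $x+b_iF$. Put $c=\sum b_i$. On $V$ we have
\[
-K_V=x+(c+2)F,\qquad x^2F=d,\qquad x^2(x+cF)=0.
\]
So $(-K_V)^3=2d(c+3)$, and the hypothesis means $c\le-2$.

Let $I=\sum q^nI_n$ be the vertical series. Using $F^2=0$ and cancelling, we get for all $n\ge0$
\[
(x+nz)^2(x+cF+nz)I_n=\kappa\,(x+(n-\alpha)z)(x+(n-1+\alpha)z)I_{n-1},
\]
where $(\kappa,\alpha)=(432,\frac16),(64,\frac14),(27,\frac13),(16,\frac12)$. Thus, after shifting $x$ by a scalar, the vertical algebra satisfies $F^2=x^2(x+cF-\kappa q)=0$. It has dimension $6$, so these are all the relations. It therefore has the local factor $R=\Lambda[x,F]/(x^2,F^2)$.

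Apply \ref{coll} with $G=F$ and $\cB=\mathsf H(V)\otimes O$. By \eqref{eq:psi}, every direction has $\xi(F)=e\,\xi(c_1)\ne0$. Hence
\[
\xi(x)/\xi(F)=1/e-(c+2)>0.
\]
But two directions are orthogonal only if $\xi(x)\xi'(F)+\xi(F)\xi'(x)=0$. So $\lambda(V)\ge3$.
\end{proof}

\begin{proposition}\label{prop:nr}
An almost nodal Fano threefold satisfying one of the conditions {\rm(i)--(v)} of Theorem~\ref{th:3} is not rational.
\end{proposition}

\begin{proof}
\emph{Cases {\rm(ii)--(iv)}.} For (iv) see \ref{rat}. A $\QQ$-factorial weak Fano threefold with terminal Gorenstein singularities has a smoothing \cite{Min}. Apply this to $\hat X$. The contractions leading to the Mori model $Y$, and its fibration, extend to the deformation \cite[11.4]{KM}. Each birational contraction has smooth image along its center. So $Y$ has only $\ca$ points and has a smoothing $Y_t$.

In case (ii), Proposition~\ref{prop:dp} applies to $Y_t$. In case (iii), $Y_t$ is a standard conic bundle, and $2K_{Z_t}+\Delta_t$ is nef for very general $t$. Now use Theorems~\ref{th:obs} and~\ref{th:sm}.

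\emph{Case {\rm(v)}.} Write the equation as $yc=\ell_1\cdots\ell_kh$, and put $m=\deg y$. Add coordinates $u_i$ and equations $u_i=\ell_i$. Obtain $T$ from $\PP(1^{4+k},m)$ by blowing up successively the proper transforms of the subspaces $y=u_i=0$. In Cox coordinates, $u_i=a_ie_i$ and $y=e_0e_1\cdots e_k$. Consider the complete intersection
\[
a_ie_i=\ell_i\quad(1\le i\le k),\qquad e_0c=a_1\cdots a_kh.
\]
At each blowup, the last equation vanishes on an exceptional $\PP^1$ only over a singular point. So this is a small modification of $X$. The planes become Cartier on it, so it is a $\QQ$-factorialization $\hat X$. The differences of the planes are orthogonal to $H$ and span a negative definite lattice of rank $k-1$. Hence $\rho(\hat X)\ge\max(k,2)$.

Denote the classes of the coordinates by the same letters. Then $a_i=H-e_i$ and $mH=\sum_{i\ge0}e_i$. The last equation has class $L=3H+e_0$. This class is base point free, because the $a_i$ do not vanish on $e_0=0$. So a general complete intersection $V$ of this type is a smoothing of $\hat X$, and $-K_V=H$.

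Take the classes $\beta_i$ with $H\cdot\beta_i=0$ and $e_j\cdot\beta_i=-\delta_{ij}$ for $i,j\ge1$. Put $q_i=Q^{\beta_i}$. The relations \eqref{eq:bat} for $\beta_i$ and $\beta_i-\beta_j$ say that
\[
\rk\begin{pmatrix}e_0&q_1e_1&\cdots&q_ke_k\\L&a_1&\cdots&a_k\end{pmatrix}\le1.
\]
Let $\Sigma\subset\PP^k$ be this determinantal scheme. If $H=0$, the minors give $e_ie_j=0$ for $i\ne j$. Since then $\sum e_i=0$, all coordinates vanish. So $\Sigma$ misses a hyperplane. It is therefore finite, of the expected length $k+1$.

The class with $H\cdot\beta=1$ and $e_i\cdot\beta=0$ for $i\ge1$ gives a relation with right side $Q^\beta H^kL^{m+3}$. This is nonzero at the points of $\Sigma$ with $L\ne0$. At a point with $L=0$ we have $e_0=-3H$ and $a_i=0$, so $k=m+3$. There we use the class with $H\cdot\beta=e_i\cdot\beta=1$ for $i\ge1$. Its relation has nonzero right side $Q^\beta e_0^3H^k$. By \eqref{eq:count}, $\lambda(V)\ge2\max(k,2)+1-k\ge3$.

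\emph{Case {\rm(i)}.} The threefolds $Y_2,Y_4,Y_6,Y_8$ have smoothings that deform to weighted complete intersections. For these, \eqref{eq:bat} reads $H^{n+1}=\kappa qH^n$. So \eqref{eq:count} gives $\lambda\ge3$.

Smooth $B_1,B_2,B_3,Y_{14}$ are nonrational; see \cite[Theorem 1.1]{P2}. A smooth $Y_{10}$ is birational to a smooth ordinary Gushel--Mukai threefold \cite[\S4]{DK}. All of these are nonrational \cite[\S5]{CCKKM}.

The blowup of a $\ca$ point on $B_2$ is a conic bundle of type $\tC_6$. The same holds for $Y_{10}$ after a flop \cite[Theorem 2]{P17}. These threefolds are weak Fano, so the argument for case (iii) applies.

It remains to treat a singular $B_1\subset\PP(1^3,2,3)$. The base point of $|\OO(1)|$ is smooth, so we may assume that $(1{:}0{:}0{:}0{:}0)$ is singular. Let $T$ be the blowup of this point. Its toric divisors have classes
\[
A,\quad A-E,\quad A-E,\quad2A-E,\quad N=3A-E,\quad E.
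\]
The blowup of $B_1$ lies in the base point free system $|2N|$. Let $V$ be a general member.

The quotient $[2N]_{2n}/[N]_n=\prod_{j=1}^n2(2N+(2j-1)z)$ extends to all integers $n$. On $V$ we have $AE=(A-E)^2(2A-E)=0$. So, after this cancellation, the term of any class $\beta$ vanishes unless $A\cdot\beta\ge0$ and $-K_V\cdot\beta=(2A-E)\cdot\beta\ge0$. Thus \ref{mirror} applies, and $I$ may be summed over all integral $\beta$. The recursions in the directions $(A\cdot\beta,E\cdot\beta)=(1,2)$ and $(0,-1)$ give
\[
AE^2=4q_1(A-E)^2N,\qquad(A-E)^2(2A-E)=4q_2EN.
\]
The first relation defines a scheme of length $3$ in $\PP^1$, on which $EN\ne0$. By \eqref{eq:count}, $\lambda(V)\ge3$.
\end{proof}

\begin{example}\label{ex}
The assumption on the singularities is needed. Let $c,h$ be general forms of degrees $3,4$ in $x_1,x_2,x_3$. The quartic double solid $x_0(wx_1-c)=h-w^2$ has one singular point, of type $\mathrm{cA}_2$. The complement of the irreducible Cartier divisor $wx_1=c$ is isomorphic to the complement of a cubic in $\PP(1^3,2)$. So this threefold is factorial and rational.

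In genus $3$, consider the quartic
\[
x_0^2x_4^2+x_0x_3^3+x_1^3x_4+x_2^4+x_2^3x_3=0.
\]
It is singular only at $(1{:}0{:}0{:}0{:}0)$ and $(0{:}0{:}0{:}0{:}1)$, and both points are of type $\mathrm{cE}_6$. Put $x_2=1$, $a=x_0x_3^3$, $b=x_4x_3^{-3}$ and $c=x_1x_3$. The equation becomes $x_3=-(a^2b^2+a+bc^3+1)$. So its intersection with the torus is an open subset of $\mathbb A^3$. The five coordinate hyperplane sections are irreducible. Hence this terminal quartic is factorial and rational.
\end{example}

\section{Proof of Theorem~\ref{th:2}}

\subsection{Beginning of the proof}
In every link of the two tables, $X$, $Y$ or $Y'$ satisfies one of the conditions of Theorem~\ref{th:3}. For $g=2$ and type $\tP$ this is (v) with $k=1$. So the converse follows from Proposition~\ref{prop:nr}.

Now let $X$ be nonrational with $g\le4$. If $|H|$ has base points, Lemma~\ref{lem:bs} gives the link $\tD_1$. Assume that $|H|$ is base point free. Let $A$ be the pullback of the ample generator of $\operatorname{Pic}(Y)$, and let $E$ be the exceptional divisor of $f$, if any. By Riemann--Roch on $S$, no class $C$ satisfies any of the following:
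\begin{itemize}
\item[(a)] $\bil CC=-2$ and $\bil HC=0$;
\item[(b)] $\bil CC=0$ and $\bil HC=\pm1$;
\item[(c)] $\bil CC\ge-2$ and $\bil HC\bil GC<0$ for some $G$ that is nef on $S$.
\end{itemize}
In (c) we can take $G=A$. We can also take $G=E$ if $\bil EE\ge0$, since $E\cap S$ is irreducible. Unless stated otherwise, we use $C=H-A$.

\subsection{Fibrations and contractions to points}
For $\tD_d$ we have $\bil AA=0$ and $\bil HA=d\le4$. Condition (b) with $C=A$ excludes $d=1$, and (a) excludes $d=g=2$.

For $\tC_\delta$ we have $\bil AA=2$, $\bil HA=12-\delta$ and $\delta\ge5$. The Hodge inequality and (a)--(c) give $\delta\le8$, and $\delta\le7$ if $g=3$.

If $f$ is birational and not of type $\tP$, then $Y$ is in Theorem~\ref{th:1}. The blowup of a smooth point lowers the genus by $4$, and that of a $\ca$ point by $1$. This gives the point blowups in the table.

\subsection{Contractions to curves, index $2$}
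Let $Y=B_d$ and $n=\bil HA$. Then
\[
m=4d-n\ge1,\qquad p=g+4d-2n\ge0,\qquad n^2>4d(g-1).
\]
We have $\bil CC=2(g+d-1-n)$, $\bil HC=2g-2-n$, $\bil AC=n-2d$, and $E=2A-H$. The solutions $(d,g,n)$ with $n\le g+d$ are excluded as follows:
\begin{itemize}
\item $(2,4,6)$ by (a), and $(3,2,4)$ by (a) with $C=2H-A$;
\item $(1,3,3)$, $(2,2,3)$, $(2,4,5)$, $(3,3,5)$ by (b);
\item $(1,2,3)$, $(2,2,4)$, $(2,3,5)$, $(3,2,5)$, $(3,3,6)$, $(3,4,7)$ by (c).
\end{itemize}
There remain $(2,2,5)$, $(3,2,6)$, $(3,2,7)$, $(3,3,7)$ and $(3,4,8)$. They give the five blowups of curves on $B_2$ and $B_3$ in the table.

\subsection{Contractions to curves, index $1$}
Put $n=\bil HE$. Then
\[
m=n+2p-2,\qquad g(Y)=g+n+p-1,\qquad n^2>4(g-1)(p-1).
\]
If $p=0$, then $m=g(Y)-g-1$, and all these cases are in the table.

Let $p=1$. Conditions (a) and (b) give $g(Y)\ge5$. Then $Y$ is an intersection of quadrics without planes \cite{P1}, so $m\ge4$. We get the three elliptic curves in the table and the case $(g,p,n)=(4,1,4)$.

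For $p\ge2$ the solutions $(g,p,n)$ are $(2,2,3)$, $(3,2,4)$, $(2,2,5)$ and $(2,3,4)$. The first is excluded by (c), the second by (a).

In the cases $(2,2,5)$, $(2,3,4)$ and $(4,1,4)$ we have $Y=Y_{14}$. A general hyperplane section of $f(S)$ is a smooth linear section of $\operatorname{Gr}(2,6)$. The classes $H$, $H$ and $E$ respectively give a $g^2_7$, a $g^2_6$ and a $g^1_4$ on it. This is impossible by \cite{Muk}.

\subsection{Matching the two sides}
If $g=2$, the involution of $X\to\PP^3$ acts by $-1$ on $\Cl(X)/\ZZ H$. So the link is symmetric, and we are done.

Let $g\ge3$. Put $G=E$ for the types $\tP$ and $(Y;\pt)$, and $G=A$ otherwise. Then $\Cl(X)=\ZZ H\oplus\ZZ G$. For $\tP$ this holds because $(2H+E)^3=16g-12$ is cube-free, so that $A=2H+E$. The class $G$ is positive on the flopping curves. Hence $G+G'\in\ZZ H$, where $G'$ is the class attached to $f'$. So the two sides have the same discriminant $\bil HG^2-(2g-2)\bil GG$, and opposite residues $\bil HG\bmod2g-2$. These pairs of invariants are as follows.

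For $g=3$: $\tD_2$ $(4,2)$; $\tD_3$ $(9,3)$; $\tD_4$ $(16,0)$; $\tC_5$ $(41,3)$; $\tC_6$ $(28,2)$; $\tC_7$ $(17,1)$; $\tP$ $(9,1)$; $(Y_6;\ca)$ $(12,2)$; $(Y_8;1,0)$ $(17,3)$; $(Y_{10};2,0)$ $(24,0)$; $(Y_{14};4,0)$ $(44,2)$; $(Y_{14};5,1)$ $(25,1)$; $(B_3;5,1)$ $(25,3)$.

For $g=4$: $\tD_2$ $(4,2)$; $\tD_3$ $(9,3)$; $\tD_4$ $(16,4)$; $\tC_5$ $(37,1)$; $\tC_6$ $(24,0)$; $\tC_7$ $(13,5)$; $\tC_8$ $(4,4)$; $\tP$ $(13,1)$; $(Y_8;\ca)$ $(16,2)$; $(B_1;\ca)$ $(4,4)$; $(Y_{14};\pt)$ $(28,4)$; $(Y_{10};1,0)$ $(21,3)$; $(Y_{14};3,0)$ $(37,5)$; $(B_3;4,0)$ $(28,2)$.

The matching pairs are those of the table, and $\tD_2$ -- $\tC_8$ with $g=4$. In this last case $G'=H-G$ has cube $0$ on both $\hat X$ and $\hat X'$. This is impossible, since a flop strictly increases the cube of a divisor that is negative on the flopping curves. \qed

\section{Proof of Theorem~\ref{th:3}}

The converse is Proposition~\ref{prop:nr}. We first carry out the reduction. Its second step is an unprojection in the sense of \cite{PR}.

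\begin{lemma}\label{lem:red}
If $X$ is not primitive, then there is a birational contraction to a Fano threefold $X^+$ with $\rk\Cl(X^+)<\rk\Cl(X)$. If $X$ is almost nodal, then so is $X^+$.
\end{lemma}

\begin{proof}
Suppose that a fixed prime divisor $E$ is not a plane. Contract it by $f\colon\hat X\to Y$. Then $Y$ is factorial, and it is smooth or $\ca$ along $f(E)$. If $f(E)$ is a curve, its anticanonical degree is $\bil HE+\bil EE\ge0$. So $-K_Y$ is nef and big. As $H$ and $f^*(-K_Y)$ are nef and differ by a positive multiple of $E$, the degrees of the other surfaces do not decrease. Hence the anticanonical morphism $Y\to X^+$ is small.

Now suppose that adjacent planes $\Pi_1,\Pi_2$ violate (P2). The system $|H|$ is base point free and maps $D=\Pi_1\cup\Pi_2$ isomorphically onto a reducible quadric. So $\omega_D=\OO_D(-2H)$, and adjunction gives
\[
0\longrightarrow\OO_X(H)\longrightarrow\OO_X(H+D)\longrightarrow\OO_D\longrightarrow0.
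\]
Thus $\OO_X(H+D)$ is globally generated and has locally two generators. Its normalized blowup $X'\to X$ is therefore small.

On $X'$ the divisor $H+D$ is base point free. It is trivial on $D$, because only the last generating section is nonzero there. A curve outside $D$ of degree $0$ is $H$-trivial. So we get a contraction $\sigma\colon X'\to X^+$ which sends $D$ to a point $P$ and contracts no other divisor. Since $K_{X'}=\sigma^*K_{X^+}+D$, the threefold $X^+$ is terminal, Gorenstein and Fano.

Let $X$ be almost nodal. Then $\hat X^+$ has only $\ca$ points away from $P$. We have $K_{X'}+S=\sigma^*(K_{X^+}+\sigma(S))$, so the pair $(X^+,\sigma(S))$ is plt. Hence the Cartier divisor $\sigma(S)$ is normal, with a point of type $\mathrm A_2$ at $P$.

Suppose that $X^+$ is factorial at $P$. Then for every $G$ some divisor $G+a\Pi_1+b\Pi_2$ with $a,b\in\ZZ$ is orthogonal to both planes. This gives $\bil G{\Pi_1-\Pi_2}=3(a-b)$, contrary to our choice.

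So $\hat X^+\to X^+$ is not an isomorphism over $P$. The preimage of $\sigma(S)$ is a nontrivial crepant partial resolution of the $\mathrm A_2$ point, and has at worst $\mathrm A_1$ points. Hence $\hat X^+$ has at worst $\ca$ points over $P$.
\end{proof}

From now on $X$ is primitive and nonrational. By Theorem~\ref{th:1} we may assume that $\rk\Cl(X)\ge2$.

\subsection{Configurations of planes}\label{planes}
Planes with distinct images have product $0$ or $1$. By (P2), adjacency is transitive among planes with distinct images. If $X$ contains a plane, there are three cases.

\emph{Case {\rm I}: $H$ is very ample.} The planes split into mutually orthogonal groups of pairwise adjacent ones. The sum of $k$ planes of a group has degree $k$ and square $k(k-3)$. By the Hodge inequality, either $k\le3$, or $k=4$, $g=3$ and the sum is $H$.

\emph{Case {\rm II}: $g\ge3$ and $X\to W$ is a double cover.} The class $H$ is not divisible in $\Cl(X)$, and $W$ contains a plane. So $W$ is not a smooth quadric, nor a cone over a curve or over the Veronese surface. It is the image of a scroll $\mathbb F(a,b,c)$ with $0\le a\le b\le c$, $b\ge1$ and $a+b+c=g-1$.

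A small modification of $X$ is a double cover of the scroll, branched in a divisor of class $4H-2(g-3)F$. It is a del Pezzo fibration of degree $2$. Smoothness of the general fiber over $(1{:}0{:}0)$ gives $3a+c\ge2(g-3)$, that is, $2b+c\le a+4$.

A horizontal plane $\Pi$ maps onto a plane of $W$ which is not a fiber. This requires $(a,b)=(0,1)$, and $\bil\Pi F=1$. A reducible fiber consists of two conjugate planes. One of them would be adjacent to $\Pi$, which contradicts (P2) with $G=F$. So horizontal planes and reducible fibers do not occur together.

If $c>b$, then $|H-cF|$ consists of one divisor, so by (P1) there is a horizontal plane. This leaves three possibilities:
\begin{itemize}
\item $(a,b,c)=(0,1,2)$, and the only planes are the two horizontal components of $H-2F$;
\item $(a,b,c)=(0,1,1)$, and for one of the two rulings all planes are horizontal, while for the other they are vertical;
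\item $a=b=c$, and the projection to $\PP^2$ gives a fibration over a surface.
\end{itemize}
In each of them a plane is orthogonal to all other planes except its conjugate, and that product is at most $2$.

\emph{Case {\rm III}: $g=2$.} The planes form $k$ conjugate pairs, each with sum $H$. Fix $\Pi_1$, and choose in every other pair the plane $\Pi_i$ adjacent to it. Then the $\Pi_i$ are pairwise adjacent.

The cover $X\to\PP^3$ is \'etale at the general point of a line common to two of them. So $\bigcup\Pi_i$ maps onto a surface $\ell_1\cdots\ell_k=0$ isomorphically in codimension $1$. This surface satisfies $S_2$, so the map is an isomorphism. Hence the coordinate of weight $3$ agrees on $\bigcup\Pi_i$ with a cubic form. Subtracting this form, we get an equation as in (v).

Let $k\ge3$. The equation shows that $F=\Pi_1+\Pi_2+\Pi_3$ is a fiber of a del Pezzo fibration of degree $3$. Every plane has product $0$ or $3$ with $F$. A line on the generic fiber would give a fixed divisor with product $1$, so there is none. By \ref{rat}, $\Cl(X)$ is generated by $H$ and vertical divisors. Components of reducible fibers are fixed, hence planes, so (v) holds. From now on we assume $k\le2$ in Case III.

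\begin{lemma}
If $X$ has a fibration over a surface, then {\rm(iii)} or {\rm(iv)} holds.
\end{lemma}

\begin{proof}
Choose $\varphi\colon\hat X\to Z$ with $\rho(Z)$ maximal. We claim that no divisor maps to a point. Otherwise its valuation restricts to a divisorial valuation of $\CC(Z)$. Since $Z$ has rational singularities, we can extract exactly this valuation by $Z'\to Z$. Every curve of $Z'$ is dominated by a divisor of $X$. So a very ample divisor on $Z'$ and its pullback to $X$ have the same section ring. The pullback is movable, hence nef on some small $\QQ$-factorialization. It defines a fibration over $Z'$, a contradiction.

Thus the MMP over $Z$ contracts divisors only to curves. It ends with a Mori model $Y\to Z$, and $Z$ is smooth. Outside a finite subset of $Z$, the map $\varphi$ is a conic bundle. Its discriminant is $\Delta+\sum C_j$, where the $C_j$ are the curves with reducible preimage. Each $\varphi^*C_j$ is a sum of two fixed divisors, hence of two planes. We have $\varphi_*H^2\equiv-4K_Z-\Delta-\sum C_j$.

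Suppose that $2K_Z+\Delta$ is negative on an extremal curve $C$. For components of $\Delta$ we have $(K_Z+\Delta)\cdot C\ge0$ \cite[\S3]{P18}. So in any case $K_Z\cdot C<0$. By \ref{rat}, $C$ is not a ruling, and $Z=\PP^2$ gives (iv). It remains to exclude a $(-1)$-curve $C$ with $\Delta\cdot C\le1$.

The divisor $\varphi^*C$ has square $-2$ and its components are fixed. So it is one plane, or two planes with product $1$. In both cases, computing its degree gives
\[
\Delta\cdot C+\sum_{C_j\ne C}C_j\cdot C=3.
\]
Hence $\sum_{C_j\ne C}\bil{\varphi^*C}{\varphi^*C_j}\ge4$. So for some plane of $\varphi^*C$, the products with the other vertical planes add up to at least $3$. But a sum of vertical planes cannot equal $H$. By \ref{planes}, these products then add up to at most $2$, a contradiction.
\end{proof}

\subsection{End of the proof}
Assume that $X$ has no fibration over a surface. Then the generic fiber of a del Pezzo fibration on $X$ has no conic bundle, since that would give a movable divisor of Iitaka dimension $2$.

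Suppose that $X$ has no planes. Then every Mori contraction of every $\hat X$ is a del Pezzo fibration. So $\rk\Cl(X)=2$, and there are two fibrations, with fibers $F,F'$ of degrees $d,d'\le4$. Both $H,F$ and $H,F'$ are bases of $\Cl(X)$. So $F'\sim aH-F$ with $a\ge1$. From $\bil{F'}{F'}=0$ we get $aH^3=2d$. This is (ii).

In Case II we have $g\le4$, all planes are horizontal, and all fibers are irreducible. The generic fiber contains a line. So a Mori contraction $\hat X\to Y$ over $\PP^1$ is birational, and it contracts a plane $\Pi$ onto a section. Then $Y\to\PP^1$ has degree $3$ and irreducible fibers. By \ref{rat} it is a Mori fibration. Finally,
\[
(-K_Y)^3=\bil{H+\Pi}{H+\Pi}=2g-2\le6.
\]
This is again (ii).

In Cases I and III, a del Pezzo fibration has degree $d=3$ or $4$. In Case III, $d=2$ is excluded because $H-F$ would have square $-2$ and degree $0$. By \ref{rat}, the generic fiber has Picard group $\ZZ H$.

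Suppose that all its fibers are irreducible. Then $\Cl(X)=\ZZ H\oplus\ZZ F$. A plane $aH+bF$ has $a>0$ and satisfies
\[
a(2g-2)+bd=1,\qquad a(1+bd)=-2.
\]
This forces $g=d=3$, so (ii) holds.

Otherwise every fibration on $X$ has a reducible fiber, which is a sum of planes. By \ref{not}, the planes then span $\Cl(X)_\QQ$. In Case III this is (v). In Case I, a group of at most three planes spans a negative semidefinite lattice. So there is a group of four planes with sum $H$, and $X$ is a quartic. Every plane has positive degree, hence belongs to this group. This is (v), and the proof is complete. \qed

\end{document}
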